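\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introA}{Theorem \ref{main}}
\newtheorem*{introB}{Theorem \ref{malnormal}}
\newtheorem*{introC}{Corollary \ref{square}}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ad}{addr}

\begin{document}

\title{An exponential bound for special covers of cube complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a compact nonpositively curved cube complex with $n$ vertices has a directly special regular cover, possibly infinite, whose valences and hyperplanes have size at most $s$. We construct a finite special cover of degree at most exponential in $ns^{O(1)}$, and show that an exponential cannot be avoided. The construction is explicit and takes one step. It does the work of the coloring measure and the iterated virtual gluing in Agol's proof of the virtual Haken conjecture, and it uses neither hyperbolicity nor hierarchies. As a consequence, every negatively curved square complex with $n$ cells has a special cover of degree at most $\exp(n^{O(1)})$. In every dimension, complexes with malnormal hyperplanes have special covers of degree bounded by a tower of four exponentials.
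\end{abstract}
\maketitle

Haglund and Wise \cite{HW} called a nonpositively curved cube complex \emph{special} if its hyperplanes avoid a short list of configurations. The fundamental group of a compact special complex embeds in a right-angled Artin group, so it is residually finite and linear over $\Z$. Agol \cite{Agol}, building on Wise \cite{Wise}, proved that every compact nonpositively curved cube complex with hyperbolic fundamental group has a finite special cover. Together with \cite{KM} and \cite{BW}, this settled the virtual Haken conjecture.

The proof gives no estimate for the degree of the cover. The explicit bounds in the literature concern examples with enough extra structure that the general theorem can be bypassed. Chu \cite{Chu} and DeBlois--Miller--Patel \cite{DMP} treat arithmetic hyperbolic $3$--manifolds defined by rational quadratic forms, using embeddings in reflection groups. Bering--Futer \cite{BF} treat alternating link complements. For arbitrary nonpositively curved square complexes, Bridson--Wilton \cite{BrW} show that even the existence of a nontrivial finite cover is undecidable.

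Agol's argument has two stages. The first uses Dehn filling to produce a regular cover $\cX\to X$, usually infinite, whose hyperplanes are compact and embedded \cite[\S4]{Agol}. The second builds a finite cover of $X$ modeled on $\cX$. It starts from an invariant measure on colorings of the hyperplanes and glues polyhedra together one color at a time, passing to a further finite cover for each color. (See \cite{ShA} for a detailed account.) Our first main result replaces the second stage by an explicit construction that costs a single exponential. We ask slightly more of $\cX$ than Agol does, in that we also forbid inter-osculation. Terminology is reviewed in Section \ref{background}.

\begin{dfn}
An edge path in a nonpositively curved cube complex is \textbf{$r$--short} if it is a concatenation of at most $r$ paths, each lying in the carrier of a hyperplane.
\end{dfn}

\newcommand\MainThm{Let $X$ be a compact connected nonpositively curved cube complex with $n$ vertices. Let $\cX\to X$ be a connected regular cover that is directly special, in which every vertex has valence at most $s$ and every hyperplane is dual to at most $s$ edges. Then for each $r\geq1$ there is a connected cover $X'\to X$ of degree at most
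\[ 2^{\,9n(2s^2)^{26r}} \]
such that the image in $X$ of every closed $r$--short path of $X'$ lifts to a closed path of $\cX$. If $r\geq2$, then $X'$ is directly special.}
\begin{introA}\MainThm\end{introA}

Nothing is assumed about finite quotients of the deck group of $\cX$, and $X'$ is generally not a quotient of $\cX$. Example \ref{sharp} shows that under these hypotheses the least degree of a special cover can be exponential in a power of $ns$. So for $r=2$ the bound is optimal up to the value of that power.

Here is the idea. A sheet of $X'$ is a finite table of numbers carried by a walker in $\cX$. From one row of the table the walker computes a coloring of the nearby vertices. The coloring says in which rows the data of those vertices are stored, and this lets the walker update the table on crossing a hyperplane. The update is a twisted form of the canonical completion of Haglund--Wise \cite{HW}, as interpreted through Shepherd's walkers and imitators \cite{ShI}. The new point is that the table supplies its own addresses. This is consistent because we arrange that \emph{every} possible row yields a coloring that separates nearby vertices of the same orbit.

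Our second main result gives bounds in terms of $X$ alone. Say that $X$ has \textbf{malnormal hyperplanes} if distinct hyperplanes of the universal cover $\wt X$ have stabilizers in $\pi_1X$ that intersect trivially. Let $\kappa(X)$ be the supremum of the diameters of the intersections of carriers of two distinct hyperplanes of $\wt X$.

\newcommand\MalThm{Let $X$ be a connected nonpositively curved cube complex with at most $n$ cells, $n\geq2$.
\begin{enumerate}
\item If $X$ is a square complex and $\kappa(X)\leq\kappa$ for an integer $\kappa\geq0$, then $X$ has a directly special cover of degree at most $2^{n^{10^5(\kappa+1)}}$.
\item If $X$ has malnormal hyperplanes, then $\kappa(X)<4n^2$, and $X$ has a directly special cover of degree at most $\exp\exp\exp\exp(n^C)$, where $C$ is an absolute constant.
\end{enumerate}}
\begin{introB}\MalThm\end{introB}

The existence of these covers follows from Agol's theorem, and earlier results on malnormal splittings are in \cite{WisePoly} and \cite{HWComb}. Our proof uses none of these, nor Wise's hierarchy theorem or malnormal special quotient theorem. Its only substantial outside input is an embedding lemma from cubical small cancellation theory. The basic examples are the negatively curved square complexes.

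\newcommand\SquareCor{Let $X$ be a connected square complex with at most $n$ cells, $n\geq2$, whose vertex links have girth at least five. Put $K=2^{n^{300000}}$. Then:
\begin{itemize}
\item $X$ has a directly special cover of degree at most $K$;
\item each nontrivial $\alpha\in\pi_1X$ represented by an edge loop of length $\ell$ lies outside a subgroup of index at most $K(\ell+1)$; and
\item $\pi_1X$ embeds in $\mathrm{GL}(2nK^2,\Z)$.
\end{itemize}}
\begin{introC}\SquareCor\end{introC}

The second assertion makes explicit, for these groups, the constant in the linear bound of Bou-Rabee--Hagen--Patel \cite{BHP} on residual finiteness growth. It is the word-length counterpart of the explicit constants in \cite{DMP}. We have not tried to optimize any exponent.

We do not obtain an unconditional bound for all closed hyperbolic $3$--manifolds. If $M$ is such a manifold, orientable and with $\pi_1M\cong\pi_1X$, then a cover $\cX$ exists by Agol's theorem. Theorem \ref{main} then gives a subgroup of index at most $2^{9n(2s^2)^{52}}$ that embeds in a right-angled Artin group. This subgroup maps onto $\Z$, so the corresponding cover of $M$ is Haken. However, crossing quasi-Fuchsian surfaces share an infinite cyclic subgroup, and Theorem \ref{malnormal} does not apply. For a given cubulation of $M$, what remains is to bound $s$, which is a problem about the Dehn filling stage.

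\section{Cubical background}\label{background}

We fix conventions and record the two facts we need. Standard material on cube complexes can be found in \cite{HW} and \cite{Wise}. Paths are edge paths, and lengths and diameters are measured in the $1$--skeleton.

\subsection{Hyperplanes and carriers}
Let $X$ be a nonpositively curved cube complex. Declaring opposite sides of a square to be equivalent generates an equivalence relation on edges. Each class is the set of edges \textbf{dual} to a \textbf{hyperplane} $W$, which is a nonpositively curved cube complex made of midcubes of $X$. The \textbf{carrier} $N(W)$ is the associated interval bundle over $W$, and it comes with a local isometry $N(W)\to X$. The vertices of $N(W)$ correspond to the oriented edges dual to $W$, each mapping to the initial vertex of its edge. By a path \emph{in the carrier} we mean the image of a path of $N(W)$. Such paths lift to paths in carriers in every cover of $X$.

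The hyperplane $W$ is \textbf{two-sided} if $N(W)$ is a trivial bundle. Two hyperplanes \textbf{cross} if they are dual to the two edges at some corner of a square. In $\wt X$, carriers embed as convex subcomplexes.

\subsection{Directly special complexes}
As in \cite{ShI}, $X$ is \textbf{directly special} if the following hold.
\begin{itemize}
\item[(S1)] Every hyperplane is two-sided.
\item[(S2)] Distinct oriented edges with the same initial vertex are dual to distinct hyperplanes.
\item[(S3)] If two edges at a vertex are dual to crossing hyperplanes, then they form the corner of a square at that vertex.
\end{itemize}
Condition (S2) says that every carrier embeds, and (S3) forbids inter-osculation. CAT(0) cube complexes are directly special, and so are covers of directly special complexes. Directly special complexes are special. In particular, if $X$ is directly special then $\pi_1X$ embeds in a right-angled Artin group with one generator for each hyperplane, by a map sending each edge to a generator or its inverse \cite{HW}.

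Suppose $X$ is directly special. For a hyperplane $W$, let $\iota_W$ be the involution of the vertex set of $X$ that exchanges the two ends of every edge dual to $W$ and fixes all other vertices. It is well defined by (S2).

\begin{lemma}\label{commute}
If $V$ and $W$ cross, then $\iota_V$ preserves the vertex set of $N(W)$, and $\iota_V\iota_W=\iota_W\iota_V$.
\end{lemma}

\begin{proof}
By (S3), a vertex $v$ lying in both carriers is a corner of a square crossed by $V$ and $W$. All four corners lie in both carriers, and both $\iota_V\iota_Wv$ and $\iota_W\iota_Vv$ are the corner opposite $v$. So $\iota_V$ preserves the vertices of $N(V)\cap N(W)$, and it fixes the other vertices of $N(W)$. The same holds with $V$ and $W$ exchanged. Off $N(V)\cap N(W)$ the two involutions therefore have disjoint supports.
\end{proof}

\subsection{Small cancellation}
Let $Y_i\to X$ be finitely many local isometries of compact connected complexes. Their universal covers embed in $\wt X$ as convex subcomplexes, called \textbf{elevations}. Assume that $\pi_1Y_i$ is normal in the stabilizer of the corresponding elevation. A \textbf{piece} of $Y_i$ is the intersection of an elevation $\wt Y_i$ with another elevation, or with the carrier of a hyperplane disjoint from $\wt Y_i$. Let $\|Y_i\|$ be the infimum of the lengths of essential closed paths in $Y_i$, so that $\|Y_i\|=\infty$ if there are none.

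\begin{thm}[Wise]\label{wise}
Suppose that every piece of each $Y_i$ has diameter less than $\|Y_i\|/24$. Let $\cX\to X$ be the cover corresponding to the normal closure of the subgroups $\pi_1Y_i$. Then every lift $Y_i\to\cX$ is an embedding, and the images of any two such lifts have connected or empty intersection.
\end{thm}

This belongs to the theory in \cite[Ch.~3--4]{Wise}. The first assertion is stated in \cite[Lem 3.3]{FW}, and the second is the one-grade case of \cite[Def 2.8, Lem 2.10]{HuW}. Both references allow $12$ in place of $24$. We use Theorem \ref{wise} only in Section \ref{sec:mal}.

\section{Finite covers from compact hyperplanes}

In this section we prove the first main result.

\begin{thm}\label{main}\MainThm\end{thm}

Subsections \ref{sec:lines} and \ref{sec:colors} turn arbitrary numerical data into colorings. Subsection \ref{sec:states} defines the sheets of the cover and the transitions between them, and Subsection \ref{sec:finish} completes the proof.

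We may assume that $X$ has an edge. Let $G$ be the deck group of $\cX\to X$, which acts freely on the vertices of $\cX$. For a vertex $x$ of $\cX$, let $B_k(x)$ be the set of vertices joined to $x$ by a $kr$--short path. Then $y\in B_k(x)$ if and only if $x\in B_k(y)$, and in that case $B_j(y)\subset B_{j+k}(x)$. Every carrier containing $x$ has all its vertices in $B_1(x)$. A vertex lies in at most $s$ carriers, each with at most $2s$ vertices, so
\[ |B_k(x)|\leq D^k,\qquad\text{where } D=(2s^2)^r. \]

\subsection{}\label{sec:lines}
To distinguish a vertex $u$ from a nearby translate $gu$, we will use a counter that advances along the orbit of $\langle g\rangle$.

A \textbf{line} is a pair $L=(g,\langle g\rangle u)$, where $g\in G-\{1\}$ and $u$ is a vertex of $\cX$ with $gu\in B_2(u)$. We say that $L$ \textbf{passes through} the vertices of the orbit $\langle g\rangle u$, which may be finite. The lines through a vertex $w$ correspond to the elements $g\neq1$ with $gw\in B_2(w)$, so there are fewer than $D^2$ of them. The group $G$ acts on lines by $\gamma(g,O)=(\gamma g\gamma^{-1},\gamma O)$. Since $G$ acts freely on vertices, the stabilizer of $L$ is $\langle g\rangle$. Put
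\[ U_L=\bigcup_{j\in\Z}B_4(g^ju),\qquad P_L=\{(x,y)\in U_L\times U_L : y\in B_3(x)\}. \]

\begin{lemma}\label{counter}
For each line $L=(g,\langle g\rangle u)$ there are an integer $q_L\leq4^{D^7}$ and a $\langle g\rangle$--invariant function $\phi_L\colon P_L\to\Z/q_L$ such that:
\begin{enumerate}
\item $\phi_L(x,y)+\phi_L(y,z)=\phi_L(x,z)$ whenever all three pairs lie in $P_L$; and
\item $\phi_L(w,gw)\neq0$ for every $w\in\langle g\rangle u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be the abelian group with a generator $[x,y]$ for each $\langle g\rangle$--orbit in $P_L$, and with the relations $[x,y]+[y,z]=[x,z]$ from (1). It has $k\leq D^4D^3$ generators. We need a homomorphism from $A$ to a cyclic group of order at most $4^k$ that does not kill $\zeta=[u,gu]$.

First, $\zeta\neq0$. Indeed, $\langle g\rangle$ acts freely on $U_L$, so there is an equivariant map $f\colon U_L\to\langle g\rangle$. Then $[x,y]\mapsto f(x)^{-1}f(y)$ defines a homomorphism $A\to\langle g\rangle$ taking $\zeta$ to $g$.

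Both $A$ and $A/\langle\zeta\rangle$ are presented by integer matrices with $k$ columns whose rows have Euclidean length at most $3$. The order of the torsion subgroup divides every minor whose size is the rank of the matrix. By Hadamard's inequality, both torsion subgroups thus have order at most $3^k$.

Write $A=\Z^b\oplus T$ with $T$ finite. If $\zeta\in T$, project to $T$ and then to a cyclic quotient in which $\zeta$ survives. Otherwise the image of $\zeta$ in $\Z^b$ is $d$ times a primitive vector, for some $d\geq1$. Then $A/\langle\zeta\rangle$ maps onto $\Z^{b-1}\oplus\Z/d$ with finite kernel, so $d\leq3^k$. There is a homomorphism $A\to\Z$ taking $\zeta$ to $d$, and we reduce it modulo $d+1\leq4^k$.
\end{proof}

Property (1) gives $\phi_L(x,x)=0$ and $\phi_L(y,x)=-\phi_L(x,y)$. We apply the lemma to one line in each $G$--orbit and translate the result. Thus
\[ q_{\gamma L}=q_L\quad\text{and}\quad\phi_{\gamma L}(\gamma x,\gamma y)=\phi_L(x,y)\qquad\text{for all }\gamma\in G. \]

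A \textbf{token} is a pair $(L,v)$ with $v\in U_L$. We write $[L,v]$ for its $G$--orbit and $\mathcal T$ for the set of these orbits. There are at most $nD^2$ orbits of lines, and each contributes at most $D^4$ orbits of tokens. Hence
\begin{equation}\label{tokens} |\mathcal T|\leq nD^6. \end{equation}
Distinct tokens at the same vertex lie in distinct orbits, because the action on vertices is free.

\subsection{}\label{sec:colors}
A \textbf{reading} at a vertex $x$ is a choice $a=(a_L)$ of an element $a_L\in\Z/q_L$ for every line $L$ with $x\in U_L$. No compatibility among the $a_L$ is required. If $w\in B_3(x)$ and $L$ passes through $w$, then $(x,w)\in P_L$, and we define the \textbf{phase} of $L$ at $w$ to be
\[ a_L+\phi_L(x,w). \]
Let $\mu(w)$ be the tuple of the phases at $w$ of all lines through $w$, \emph{indexed by the orbits} $[L,w]$. With this indexing, the set of possible tuples depends only on the orbit $Gw$. It has at most $R=4^{D^9}$ elements. For each orbit of vertices, we identify this set once and for all with a subset of $\{1,\dots,R\}$.

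\begin{lemma}\label{raw}
Let $w,w'\in B_3(x)$ be distinct vertices in the same $G$--orbit, with $w'\in B_2(w)$. Then $\mu(w)\neq\mu(w')$ for every reading at $x$.
\end{lemma}

\begin{proof}
Write $w'=gw$ and $L=(g,\langle g\rangle w)$. Since $gL=L$, we have $[L,w]=[L,w']$. The entries of $\mu(w')$ and $\mu(w)$ at this index differ by $\phi_L(x,gw)-\phi_L(x,w)=\phi_L(w,gw)\neq0$.
\end{proof}

Using $\mu$ itself as the coloring would lead to a doubly exponential bound. We save an exponential by one round of Linial's color reduction \cite{Linial}. Put $m=2D^{11}$.

\begin{lemma}\label{hash}
There are functions $h_1,\dots,h_m\colon\{1,\dots,R\}\to\{1,\dots,2D^2\}$ with the following property. For every $t\in\{1,\dots,R\}$ and every set $S$ of fewer than $D^2$ other elements, some $i$ satisfies $h_i(t)\notin h_i(S)$.
\end{lemma}

\begin{proof}
Choose the functions independently and uniformly at random. For a given pair $(t,S)$, each $h_i$ fails with probability less than $1/2$, so all fail with probability less than $2^{-m}$. There are at most $R^{D^2}=2^m$ pairs with $S$ nonempty.
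\end{proof}

The set of \textbf{colors} is $\Lambda=\{1,\dots,m\}\times\{1,\dots,2D^2\}$, so $|\Lambda|=4D^{13}$. A reading at $x$ determines a \textbf{coloring} $\lambda\colon B_1(x)\to\Lambda$ as follows. For $w\in B_1(x)$ we have $B_2(w)\subset B_3(x)$, so we may set
\[ S_w=\{\mu(w') : w'\in B_2(w)\cap Gw,\ w'\neq w\}. \]
This set has fewer than $D^2$ elements and omits $\mu(w)$, by Lemma \ref{raw}. Let $i$ be least with $h_i(\mu(w))\notin h_i(S_w)$, and define $\lambda(w)=(i,h_i(\mu(w)))$.

\begin{lemma}\label{proper}
For every reading at $x$, distinct vertices of $B_1(x)$ in the same $G$--orbit have distinct colors. The color of $w$ depends only on the phases at the vertices of $B_2(w)$.
\end{lemma}

\begin{proof}
If $w$ and $w'$ are two such vertices, then $w'\in B_2(w)$, so $\mu(w')\in S_w$. If their colors have the same first coordinate $i$, the second coordinates differ by the choice of $i$ for $w$. The last assertion is part of the definition.
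\end{proof}

\subsection{}\label{sec:states}
A \textbf{table} is a function $\tau$ on $\Lambda\times\mathcal T$ with $\tau(c,[L,v])\in\Z/q_L$. Given a vertex $x$, a color $c$ and a table $\tau$, row $c$ of the table provides a reading at $x$:
\begin{equation}\label{read} a_L=\tau(c,[L,x]). \end{equation}

\begin{dfn}
The pair $(c,\tau)$ is a \textbf{state} at $x$ if the coloring $\lambda$ determined by the reading \eqref{read} satisfies $\lambda(x)=c$.
\end{dfn}

States exist: take any reading at $x$, let $c$ be the resulting color of $x$, enter the reading in row $c$, and fill the rest of the table arbitrarily. By \eqref{tokens}, the number of states at $x$ is at most
\begin{equation}\label{count}
4D^{13}\cdot\big(4^{D^7}\big)^{4D^{13}\cdot nD^6}\leq2^{9nD^{26}}.
\end{equation}

Fix a state $(c,\tau)$ at $x$, with coloring $\lambda$. The \textbf{address} of a token $(L,v)$ with $v\in B_1(x)$ is
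\[ \ad(L,v)=(\lambda(v),[L,v])\in\Lambda\times\mathcal T. \]
Distinct tokens have distinct addresses. Indeed, if two have the same address, then they are $(L,v)$ and $(\gamma L,\gamma v)$ for some $\gamma\in G$, and $\lambda(v)=\lambda(\gamma v)$. Lemma \ref{proper} gives $\gamma v=v$, so $\gamma=1$.

Call a hyperplane $W$ \textbf{active} for a line $L$ if $N(W)$ meets $B_3(w)$ for some vertex $w$ on $L$. In that case all vertices of $N(W)$ lie in $U_L$. This notion does not depend on any state.

Now let $e$ be an oriented edge from $x$ to $x'$, dual to $W$. The \textbf{move along $e$} takes $(c,\tau)$ to $(c',\tau')$, where $c'=\lambda(x')$ and
\begin{equation}\label{move}
\tau'\big(\ad(L,\iota_Wv)\big)=\tau\big(\ad(L,v)\big)+\phi_L(v,\iota_Wv)
\end{equation}
for every line $L$ for which $W$ is active and every vertex $v$ of $N(W)$. All other entries of the table are unchanged. This is well defined, since the vertices of $N(W)$ lie in $B_1(x)$ and the addresses involved are distinct.

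\begin{lemma}\label{consistent}
The pair $(c',\tau')$ is a state at $x'$, and its coloring $\lambda'$ agrees with $\lambda$ on $B_1(x)\cap B_1(x')$.
\end{lemma}

\begin{proof}
Let $a$ be the reading at $x$ given by $(c,\tau)$. Let $a'$ be the reading at $x'$ given by $(c',\tau')$, with coloring $\lambda'$. Suppose $L$ passes through a vertex $w\in B_3(x)\cap B_3(x')$. Then $W$ is active for $L$, because $x\in N(W)$. We have $\ad(L,x)=(c,[L,x])$ since $\lambda(x)=c$, and $\ad(L,x')=(c',[L,x'])$. So \eqref{move} with $v=x$ reads $a'_L=a_L+\phi_L(x,x')$, and therefore
\[ a'_L+\phi_L(x',w)=a_L+\phi_L(x,w). \]
The two readings thus give the same phases on $B_3(x)\cap B_3(x')$. This set contains $B_2(v)$ for each $v\in B_1(x)\cap B_1(x')$, so $\lambda'(v)=\lambda(v)$ by Lemma \ref{proper}. In particular $\lambda'(x')=\lambda(x')=c'$.
\end{proof}

A line that first comes into view at $x'$ may read an entry of the table that was last used for some unrelated line. This does no harm, because Lemma \ref{proper} holds for every reading.

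\begin{prop}\label{flat}
The moves along an oriented edge and along its reverse are mutually inverse. The composite of the four moves around a square is the identity.
\end{prop}

\begin{proof}
Consider a path that crosses an edge and returns, or that goes once around a square. Let $F$ be the set of vertices in the carriers of the one or two hyperplanes that it crosses. Every vertex $y$ of the path lies in each of these carriers, so $F\subset B_1(y)$. By Lemma \ref{consistent}, all states met along the path give the same coloring of $F$. So the final color equals the initial one, and all the moves use the same addresses for tokens at vertices of $F$. They change no entries at other addresses.

We may therefore treat each line $L$ separately, regarding the entries at its addresses as a function $t\colon F\cap U_L\to\Z/q_L$. Crossing a hyperplane $W$ applies an operator $\sigma_W$ to $t$. If $W$ is not active for $L$, then $\sigma_W$ is the identity. Otherwise
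\[ (\sigma_Wt)(\iota_Wv)=t(v)+\phi_L(v,\iota_Wv) \]
for all $v$, including those fixed by $\iota_W$. Since $\phi_L$ is antisymmetric, $\sigma_W^2=1$. This proves the first assertion.

For the second, it suffices to show that $\sigma_V$ and $\sigma_W$ commute when $V$ and $W$ cross and both are active for $L$. We claim that
\[ \phi_L(v,\iota_Wv)+\phi_L(\iota_Wv,\iota_V\iota_Wv)=\phi_L(v,\iota_V\iota_Wv). \]
If $v\notin N(W)$, this holds because $\iota_Wv=v$. If $v\in N(W)$, then all three vertices lie in $N(W)$ by Lemma \ref{commute}, and Lemma \ref{counter}(1) applies. Hence
\[ (\sigma_V\sigma_Wt)(\iota_V\iota_Wv)=t(v)+\phi_L(v,\iota_V\iota_Wv). \]
As $\iota_V\iota_W=\iota_W\iota_V$, the same formula describes $\sigma_W\sigma_Vt$.
\end{proof}

\subsection{}\label{sec:finish}
We can now assemble the cover.

\begin{proof}[Proof of Theorem \ref{main}]
All of the constructions above are $G$--equivariant, and tables are indexed by $G$--orbits. So a pair $(c,\tau)$ is a state at $x$ if and only if it is a state at $\gamma x$, and the moves along $e$ and $\gamma e$ are the same map. States and moves are therefore attached to the vertices and oriented edges of $X$.

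By Proposition \ref{flat}, they define a cover of the $1$--skeleton of $X$ in which the boundary of every square lifts to closed paths. This extends to a cover of $X$. Let $X'$ be one of its components. By \eqref{count}, its degree is at most $2^{9nD^{26}}$, which is the stated bound.

Let $p$ be a closed $r$--short path in $X'$, based at a state $(c,\tau)$. Lift its image in $X$ to a path in $\cX$ from $x$ to $\gamma x$, where $\gamma\in G$. The moves along this path carry the state $(c,\tau)$ at $x$ to the state $(c,\tau)$ at $\gamma x$. Every vertex $y$ of the path satisfies $x\in B_1(y)$. By Lemma \ref{consistent}, the vertex $x$ keeps the color $c$ throughout. In the final state, $\gamma x$ also has color $c$, by the definition of a state. Lemma \ref{proper} now gives $\gamma x=x$, so the lift is closed.

Finally suppose $r\geq2$, and let $\cZ$ be the fiber product of $X'$ and $\cX$ over $X$. It covers $\cX$, so it is directly special. We have just shown that every closed $2$--short path of $X'$ lifts to closed paths of $\cZ$. Each way in which $X'$ could fail to be directly special is witnessed by such a path:
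\begin{itemize}
\item If (S1) fails for $W$, take a closed path of $N(W)$ over which the interval bundle is nontrivial.
\item If (S2) fails for $W$, take a path of $N(W)$ joining two distinct vertices that have the same image in $X'$.
\item If (S3) fails for $V$ and $W$, take paths of $N(V)$ and $N(W)$ from the two edges at a corner where they cross to the two offending edges. Follow the first by the reverse of the second.
\end{itemize}
In each case, a closed lift of the path exhibits the same failure in $\cZ$. Hence $X'$ is directly special.
\end{proof}

\subsection{}
The exponential in Theorem \ref{main} is needed even for square complexes.

\begin{example}\label{sharp}
For a prime $p$, let $\Theta_p$ be the graph with two vertices joined by $p$ edges. Let $X_p$ be the mapping torus of the automorphism that fixes both vertices and permutes the edges cyclically, with the circle direction divided into two edges. Its $p$--fold cyclic cover is the product of $\Theta_p$ with a cycle of length $2p$. This product is directly special, and each of its hyperplanes is dual to at most $2p$ edges.

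For $k\geq2$, let $X$ be the wedge of the $X_p$ over all primes $p\leq k$. Let $\cX$ be the cover given by the natural map from $\pi_1X$ to the free product of the groups $\Z/p$. It consists of copies of the products above, meeting only at vertices. So Theorem \ref{main} applies with $n\leq4k$ and $s=2k^2$.

Consider any finite cover of $X$ satisfying (S2), and let $t_p$ be the loop of length two in the circle direction of $X_p$ at the wedge point. Suppose $t_p^j$ lifts to a closed path at a vertex $y$. Parallel transport along this path rotates the $p$ edges at $y$ that lie over $\Theta_p$ by $j$ steps, so (S2) forces $p\mid j$. Thus every cycle of $t_p$ on the fiber has length divisible by $p$, and $p$ divides the degree. By Chebyshev's estimate the degree is at least
\[ \prod_{p\leq k}p\geq e^{ck}\geq e^{\frac c2(ns)^{1/3}} \]
for an absolute constant $c>0$. The self-osculations used here are direct, so the same bound holds for special covers in the original sense of \cite{HW}.
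\end{example}

\section{Complexes with malnormal hyperplanes}\label{sec:mal}

To apply Theorem \ref{main} we need a cover $\cX$ with hyperplanes of controlled size. Subsection \ref{sec:fill} obtains one from finite covers of the individual carriers. Subsection \ref{sec:systole} constructs those covers and proves the second main result.

\subsection{}\label{sec:fill}
As in the first stage of \cite{Agol}, we kill finite-index subgroups of the hyperplane groups. When carriers have bounded overlaps, this is a cubical small cancellation quotient, as observed for a single hyperplane in \cite[\S1]{AH}.

\begin{prop}\label{fill}
Let $X$ be a connected nonpositively curved cube complex with at most $n$ cells and $\kappa(X)\leq\kappa$. Suppose that for each hyperplane $W$, the carrier $N(W)$ has a connected regular cover $Y_W$ of degree at most $d$ that is a trivial interval bundle and satisfies $\|Y_W\|>24\kappa$. Then $X$ has a cover $\cX$ satisfying the hypotheses of Theorem \ref{main} with $s=2nd$.
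\end{prop}

\begin{proof}
The elevations of the local isometries $Y_W\to X$ are the carriers in $\wt X$. An element that stabilizes a carrier also stabilizes its hyperplane. Otherwise the carrier would have diameter at most $\kappa$ and so be finite, while $\pi_1X$ is torsion-free and acts freely. Hence $\pi_1Y_W$ is normal in the stabilizer of its elevation. Every piece is an intersection of carriers of distinct hyperplanes, so it has diameter at most $\kappa$. Let $\cX$ be the regular cover given by Theorem \ref{wise}.

Let $V$ be a hyperplane of $\cX$ lying over $W$. Some lift $Y_W\to\cX$ factors through a covering map $Y_W\to N(V)$. Since the lift is an embedding, $N(V)$ is an embedded copy of $Y_W$. This gives (S1) and (S2), and shows that $V$ is dual to at most $nd$ edges. Vertices have valence at most $2n$.

For (S3), suppose that $V_1$ and $V_2$ cross at a corner with vertex $x$, and that both are dual to edges at a vertex $y$. By Theorem \ref{wise}, there is a path from $x$ to $y$ in $N(V_1)\cap N(V_2)$. Lift it to $\wt X$. The lift lies in the carriers of two crossing hyperplanes over $V_1$ and $V_2$. Since $\wt X$ satisfies (S3), their dual edges at the end of the lift form the corner of a square. So the two edges at $y$ do as well.
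\end{proof}

\subsection{}\label{sec:systole}
It remains to find covers of the carriers without short essential loops. For square complexes we use congruence quotients of free groups. In higher dimensions we apply Theorem \ref{main} to the hyperplanes themselves.

\begin{thm}\label{malnormal}\MalThm\end{thm}

\begin{proof}
The projection $N(W)\to W$ is a homotopy equivalence that does not lengthen paths. So it suffices to find a regular cover of each $W$ with no short essential loops. We then pass to a regular cover of at most twice the degree to trivialize the interval bundle.

(1) Put $l=24(\kappa+1)$. Each hyperplane $W$ is a graph with at most $2n$ edges. A spanning tree gives a free basis of $\pi_1W$ with at most $2n$ elements, in which a closed path of length at most $l$ is conjugate to a word of length at most $l$. Send the $j$th basis element to
\[ \begin{pmatrix}1&2\\0&1\end{pmatrix}^{j}\begin{pmatrix}1&0\\2&1\end{pmatrix}\begin{pmatrix}1&2\\0&1\end{pmatrix}^{-j}=\begin{pmatrix}1+4j&-8j^2\\2&1-4j\end{pmatrix}. \]
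This embeds $\pi_1W$ in $\mathrm{SL}(2,\Z)$, because the two elementary matrices freely generate a free group. The displayed matrices and their inverses have absolute row sums at most $52n^2\leq n^8$. A nontrivial word of length at most $l$ therefore has entries of absolute value at most $n^{8l}$, and it remains nontrivial modulo $q=n^{8l+1}$.

The kernel of reduction modulo $q$ has index at most $q^3$. So Proposition \ref{fill} applies with $d=2q^3$, and gives $s=4nq^3\leq n^{25l}$. Theorem \ref{main} with $r=2$ now yields a directly special cover whose degree has binary logarithm at most
\[ 9n\,(2n^{50l})^{52}\leq n^{2653\,l}\leq n^{10^5(\kappa+1)}. \]

(2) Take a geodesic in the intersection of the carriers of two distinct hyperplanes of $\wt X$. Each of its vertices is the initial vertex of one oriented edge dual to each hyperplane. Record the images in $X$ of these two oriented edges. There are at most $4n^2$ possible records. If two vertices had the same record, the deck transformation taking one to the other would stabilize both hyperplanes, contrary to malnormality. Since the intersection is convex, $\kappa(X)<4n^2$.

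Let $W$ be a hyperplane of $X$. As a cube complex it has at most $n$ vertices and $2n$ edges, and its universal cover is a hyperplane $\wt W$ of $\wt X$. Each hyperplane of $\wt W$ is its intersection with another hyperplane of $\wt X$, so it has trivial stabilizer in $\pi_1W$. Its dual edges therefore map injectively to the edges of $W$. Also, $\wt W$ is CAT(0), hence directly special.

Thus Theorem \ref{main} applies to $\wt W\to W$ with $s=4n$. Take $r=96n^2$. Every path of length at most $r$ is $r$--short, so we obtain a cover of $W$ with no essential closed path of length at most $96n^2$. Its degree is at most
\[ d_0=2^{9n(32n^2)^{26r}}=\exp\exp\big(O(n^2\log n)\big). \]
Passing to the normal core, we may apply Proposition \ref{fill} with $\kappa=4n^2$ and $d=2\cdot d_0!$. A second application of Theorem \ref{main}, now to $X$ and with $r=2$, gives the stated bound.
\end{proof}

\section{Explicit constants}

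For negatively curved square complexes, $\kappa(X)$ can be bounded by looking at vertex links.

\begin{lemma}\label{overlap}
Let $X$ be a nonpositively curved square complex in which every edge has an endpoint whose link has girth at least five. Then $\kappa(X)\leq2$.
\end{lemma}

\begin{proof}
Let $V\neq W$ be hyperplanes of $\wt X$, and let $p$ be a geodesic in the convex subcomplex $N(V)\cap N(W)$. An edge of a carrier is dual either to its hyperplane or to one that crosses it.

Suppose $V$ and $W$ cross. No hyperplane crosses both, since $\wt X$ has no $3$--cubes. So every edge of $p$ is dual to $V$ or $W$. A geodesic crosses each hyperplane at most once, so $p$ has length at most two.

Suppose instead that they do not cross. Then no edge of $p$ is dual to either. At an interior vertex $v$ of $p$, each of the two edges of $p$ forms the corner of a square with the edge dual to $V$, and another with the edge dual to $W$. This gives a $4$--cycle in the link of $v$. By hypothesis $p$ cannot have two consecutive interior vertices, so again its length is at most two.
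\end{proof}

\begin{cor}\label{square}\SquareCor\end{cor}

\begin{proof}
Lemma \ref{overlap} and Theorem \ref{malnormal}(1) give a directly special cover $X'$ of degree at most $K$. Its fundamental group embeds in a right-angled Artin group $A$ with at most $nK$ generators.

If $\alpha\notin\pi_1X'$, the second assertion is immediate. Otherwise $\alpha$ maps to a nontrivial element of $A$ of word length at most $\ell$. By \cite[Thm 1.1]{BHP}, such an element lies outside a subgroup of $A$ of index at most $\ell+1$. The preimage of this subgroup in $\pi_1X'$ has index at most $K(\ell+1)$ in $\pi_1X$.

By \cite{DJ}, $A$ embeds in a right-angled Coxeter group with at most $2nK$ generators. The reflection representation then embeds $\pi_1X'$ in $\mathrm{GL}(2nK,\Z)$. Inducing to $\pi_1X$ proves the last assertion.
\end{proof}

\begin{example}
Let $P$ be a finite connected polygonal complex whose faces have at least five sides and whose vertex links have girth at least five. Divide each face into squares by joining its center to the midpoints of its sides. In the resulting square complex, the links of the old vertices and of the centers have girth at least five. The links of the midpoints are complete bipartite graphs, and no edge joins two midpoints. So Lemma \ref{overlap} applies, and all three conclusions of Corollary \ref{square} hold, with $n$ the number of cells of the subdivision.
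\end{example}

\end{document}
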